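\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of #1.} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\M}{\mathsf M}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{\textbf{The long-time tail of the random Lorentz gas}}
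\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider planar Lorentz gases with finite horizon whose scatterers are determined, through a local rule, by i.i.d.\ labels with finitely many values. We prove that the autocorrelation of the displacement between collisions is $-An^{-2}+o(n^{-2})$, and that the mean square displacement in real time is $2Dt+2A\log t+o(\log t)$. We give a formula for $A$ and show that $A>0$ whenever the ensemble contains two periodic configurations with different conductivities, as happens for explicit random packings of discs. This is the long-time tail predicted by Ernst and Weijland in 1971. We assume neither low density, nor weak disorder, nor recurrence.

\bigskip\noindent
\textbf{Mathematics Subject Classification (2020):} 37C83, 37A25, 37A40, 82C05, 35B27.

\bigskip\noindent
\textbf{Keywords:} hyperbolic billiards, random Lorentz gas, decay of correlations, long-time tails, stochastic homogenization.
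\end{abstract}

\section{Introduction}

Consider a point particle moving with unit speed among fixed convex scatterers, which reflect it elastically. In equilibrium its velocity $\mathbf v_t$ is a stationary process. The \emph{velocity autocorrelation function} in the direction $e$ is
\begin{equation}\label{eq:vacf}
C(t)=\mathbf E\big[(e\cdot\mathbf v_0)(e\cdot\mathbf v_t)\big].
\end{equation}
Its integral is the diffusion coefficient, and its decay measures how fast the particle forgets where it was heading.

For a periodic planar configuration with finite horizon, correlations decay exponentially, for the collision map \cite{Y} and for the flow \cite{BDL}. A random configuration is expected to behave differently. Soon after algebraic tails were observed in simulations of fluids \cite{AW}, Ernst and Weijland \cite{EW} predicted from kinetic theory that a random Lorentz gas in dimension $d$ has
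\begin{equation}\label{eq:EW}
C(t)\sim-A\,t^{-d/2-1},\qquad A>0.
\end{equation}
The mode-coupling theory of \cite{EMDB} extends the prediction to general random media and relates $A$ to the spatial fluctuations of the conductivity. The tail has been observed numerically \cite{HF}, and computed to first order in the density for a stochastic lattice model \cite{NVE}.

The rigorous literature on aperiodic Lorentz gases is far from \eqref{eq:EW}. Lenci \cite{L1} showed that recurrent gases are ergodic, and studied i.i.d.\ ensembles in \cite{L2}. Canestrari and Lenci \cite{CL} proved that recurrent gases are K-mixing, and deduced a decay of correlations with no rate. Diffusion has been obtained for local perturbations of periodic gases \cite{DSV} and in regimes of vanishing density \cite{LT}, and a model with ``lazy gates'' is treated in \cite{DL1}. We refer to \cite[Section 5.6.3]{DL2} for a recent account of the problem.

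In this paper we prove the $t^{-2}$ tail, with its exact amplitude, for random planar Lorentz gases with finite horizon. When time is counted in collisions, \eqref{eq:EW} holds as written. In real time it holds after averaging over a fixed time scale, and it produces a logarithmic term in the mean square displacement. To our knowledge, this is the first proof of a long-time tail caused by static disorder in a deterministic particle system.

The proof runs as follows. We project the dynamics onto the functions that only depend on the lattice site of the collision, in the manner of Zwanzig and Mori \cite{Z,Mo}. The Laplace transform of $C$ is then expressed exactly through an operator $L_\lambda$ on $\Z^2$, which is symmetric because the billiard is reversible. The key dynamical fact is that the memory kernel of this projection decays exponentially, for \emph{every} configuration, even though the correlations do not. We derive it from the Lasota--Yorke inequalities of Demers and Zhang \cite{DZ1,DZ2} and a uniform version of the Hopf argument. As a result, $L_\lambda$ is an elliptic operator that depends almost locally on the labels. In two dimensions the variance of its corrector diverges like $\log(1/\lambda)$. This gives the Laplace transform a singularity $-A\lambda\log\lambda$, and hence gives the tail.

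The analysis of $L_\lambda$ borrows from quantitative homogenization. For random conductances, the optimal upper bound corresponding to \eqref{eq:EW} is in \cite{GNO}, and the fluctuations of the corrector are described in \cite{MO,AKM,DGO}. We use the sensitivity calculus of \cite{GO}, annealed Meyers estimates and duality as in \cite{DO}, a planar route to moment bounds in the spirit of \cite{BMN}, and the lexicographic martingale of \cite{BSW}. Our operator has infinite range, a non-local mass term and no maximum principle, and $\lambda$ is complex, so we prove the estimates we need.

Section \ref{sec:setting} states the results, together with an abstract theorem on lattice operators. The latter is proved in Section \ref{sec:abstract} and applied to billiards in Section \ref{sec:billiards}. Two analytic lemmata are in the Appendix.

\medskip
Throughout, $c,C>0$ are constants that may change from line to line. For functions on $\Z^2$ we write $\la u,v\ra=\sum_xu(x)\cdot v(x)$, with no complex conjugation, and $|u|_2$ for the $\ell^2$ norm. The discrete gradient is $\nabla_iu(x)=u(x+\mathbf e_i)-u(x)$, and $\nabla^*$ is its adjoint. Repeated coordinate indices are summed.

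\section{Setting and results}\label{sec:setting}

Fix a lattice in the Euclidean plane and take coordinates in one of its bases $\mathbf e_1,\mathbf e_2$, so that the lattice is $\Z^2$. Dot products refer to these coordinates, while the billiard dynamics refers to the Euclidean metric. Let $\mathsf S$ be a finite set and $\Omega=\mathsf S^{\Z^2}$, with shifts $\theta_x$. Under $\mathbb P$ the \emph{labels} $\omega_x$ are i.i.d., and each value has positive probability. A \emph{random Lorentz gas} is specified by the following data.

\begin{itemize}
\item[(RLG1)] (Local rule) To each site $x$ is attached a finite non-empty family $x+\mathscr O(\theta_x\omega)$ of scatterers, where $\mathscr O(\omega)$ depends on finitely many labels. The scatterers are compact convex sets with $C^3$ boundary of strictly positive curvature. They are pairwise disjoint for every $\omega$.
\item[(RLG2)] (Finite horizon) There is $\tau_M$ such that, for every $\omega$, each segment of length $\tau_M$ meets the interior of a scatterer.
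\end{itemize}

Let $\cM_i$ be the cylinder of outgoing unit vectors on the $i$-th scatterer, with the usual coordinates $(r,\varphi)$, and let $\cN_x$ be the union of the cylinders attached to $x$. The collision map $\cF$ on $\cM=\bigcup_x\cN_x$ preserves $d\mu=\cos\varphi\,dr\,d\varphi$. We denote by $\mathbf q$ the position and by $\tau$ the free path. Since there are finitely many local patterns, $\tau\ge\tau_m>0$.

A function of $\omega$ and of a phase point, or of one or two sites, is \emph{stationary} if it is invariant under simultaneous translations. For a stationary function $g$ on $\cM$ put
\[
\M(g)=\E\int_{\cN_0}g\,d\mu .
\]
By the ergodic theorem, $\M(g)$ is the integral of $g$ per lattice site in almost every single configuration. In particular $\M$ is $\cF$-invariant. Fix $e\in\R^2\setminus\{0\}$ and set
\[
\Delta=e\cdot(\mathbf q\circ\cF-\mathbf q),\qquad C_n=\frac{\M(\Delta\;\Delta\circ\cF^n)}{\M(1)} .
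\]
In real time, $\mathbf E$ refers to the normalized Liouville measure $\mathbb P(d\omega)\,\mu(dw)\,ds/\M(\tau)$ on $\{w\in\cN_0,\ 0\le s<\tau(w)\}$, and $C(t)$ is given by \eqref{eq:vacf}.

\begin{theorem}[Long-time tail]\label{thm:tail}
Assume (RLG1)--(RLG2). There are $D>0$ and $A\ge0$, with $A$ given by \eqref{eq:A} below, such that:
\begin{enumerate}
\item[a)] $\lim_{n\to\infty}n^2C_n=-A$;
\item[b)] $\mathbf E\,(e\cdot(\mathbf q_t-\mathbf q_0))^2=2Dt+2A\log t+o(\log t)$ as $t\to\infty$;
\item[c)] $\lim_{t\to\infty}t^2(\vartheta*C)(t)=-A$ for every even Schwartz function $\vartheta$ of integral one whose Fourier transform is supported in a certain fixed neighborhood of $0$.
\end{enumerate}
\end{theorem}

A periodic $\varpi\in\Omega$ defines a periodic Lorentz gas. Its \emph{conductivity} is the symmetric matrix $\sigma_\varpi$ given by the Green--Kubo formula
\[
e\cdot\sigma_\varpi e=\tfrac12\M(\Delta^2)+\sum_{n\ge1}\M(\Delta\;\Delta\circ\cF^n),
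\]
where $\mathbb P$ is replaced by the uniform measure on the translates of $\varpi$. The series converges by \cite{Y}.

\begin{theorem}\label{thm:pos}
If $\sigma_\varpi e\ne\sigma_{\varpi'}e$ for two periodic configurations $\varpi,\varpi'\in\Omega$, then $A>0$.
\end{theorem}

Here is an example. Take the triangular lattice of spacing $2$, with labels in $\{0,1\}$. Center at each site a disc of radius $1/2$ if the label is $0$, and of radius $1$ if it is $1$. On each edge, these discs leave uncovered a segment of length $1$, $1/2$ or $0$. In the first two cases add the disc having this segment as a diameter. Finally multiply all radii by $\gamma<1$, keeping the centers fixed.

\begin{corollary}\label{cor:example}
If $\gamma$ is close enough to $1$, this gas satisfies (RLG1)--(RLG2), and $A>0$ for every $e\neq0$ and every value of $\mathbb P(\omega_0=1)\in(0,1)$.
\end{corollary}

We now state the abstract result. A stationary kernel $K^\omega(x,y)$, scalar or matrix valued, is \emph{quasi-local} if $|K^\omega(x,y)|\le Ce^{-c|x-y|}$ and
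\[
|K^\omega(x,y)-K^{\omega'}(x,y)|\le Ce^{-c(R+|x-y|)}
\]
whenever $\omega$ and $\omega'$ agree within distance $R$ of $x$. A stationary field is quasi-local if the corresponding diagonal kernel is. The expectation of a stationary field means that of its value at $0$. For complex $|\lambda|<\lambda_0$ consider
\[
L_\lambda=\nabla^*a\nabla+\lambda m_\lambda,\qquad f_\lambda=-\nabla^*ae+\lambda\rho_\lambda,
\]
where $a$ is a $2\times2$ matrix kernel, $m_\lambda$ is a scalar kernel and $\rho_\lambda$ is a field.

\begin{itemize}
\item[(H1)] (Locality) $a$, $m_\lambda$, $\rho_\lambda$ are quasi-local, uniformly in $\lambda$, and analytic in $\lambda$.
\item[(H2)] (Symmetry) The operators $a$ and $m_\lambda$ are symmetric. All the data are real for real $\lambda$.
\item[(H3)] (Coercivity) For all $\omega$, real $u\in\ell^2$ and $0<\lambda<\lambda_0$,
\[
\la u,L_0u\ra\ge c|\nabla u|_2^2,\qquad\la u,L_\lambda u\ra\ge c\lambda|u|_2^2 .
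\]
\end{itemize}

Cutting off a stationary field outside a large box, we see that inequalities like those in (H3) also hold for stationary fields, with expectations in place of sums. Hence $\bar m=\E[m_01]>0$. By Lax--Milgram there is a unique stationary field $E_e$ such that $\nabla^*aE_e=0$ and $E_e-e$ is an $L^2(\Omega)$-limit of gradients of bounded stationary fields. Write $E_i=E_{\mathbf e_i}$. The \emph{homogenized matrix} is defined by $\bar ae=\E[aE_e]$. It is symmetric, since $\bar a_{ij}=\E[E_i\cdot aE_j]$. The uniform measure on the translates of a periodic $\varpi$ defines $\bar a_\varpi$ in the same way.

If $\omega'$ differs from $\omega$ at finitely many sites, the \emph{polarization} of this defect is
\[
P_i(\omega,\omega')=\big\la E_i^\omega,(a^\omega-a^{\omega'})E_e^{\omega'}\big\ra .
\]
Let $\omega^z$ be $\omega$ with $\omega_z$ replaced by an independent copy. Let $\mathfrak F_z$ be generated by the $\omega_y$ with $y\le z$ in the lexicographic order. We put
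\begin{equation}\label{eq:A}
\xi_i=\E[P_i(\omega,\omega^0)\,|\,\mathfrak F_0],\qquad V_{ij}=\E[\xi_i\xi_j],\qquad
A=\frac{\operatorname{tr}(\bar a^{-1}V)}{8\pi\sqrt{\det\bar a}} .
\end{equation}

\begin{theorem}\label{thm:abstract}
Assume (H1)--(H3). Then $\bar a$ and all $\bar a_\varpi$ are positive definite, and $V$ is finite. After decreasing $\lambda_0$, the function $H(\lambda)=\E[f_\lambda\,L_\lambda^{-1}f_\lambda]$ is analytic in $\Sigma=\{0<|\lambda|<\lambda_0,\ |\arg\lambda|<3\pi/4\}$, and:
\begin{enumerate}
\item[a)] $H(\lambda)\to e\cdot\E[ae]-e\cdot\bar ae$ as $\lambda\to0$ in $\Sigma$, and the same holds for periodic configurations;
\item[b)] $\lambda H''(\lambda)\to\bar mA$ as $\lambda\to0$, uniformly for $|\arg\lambda|\le2\pi/3$;
\item[c)] if $A=0$, then $\bar a_\varpi e=\bar ae$ for every periodic $\varpi$.
\end{enumerate}
\end{theorem}

\section{Proof of the abstract theorem}\label{sec:abstract}

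In this section $\lambda\in\Sigma$, $\ve=|\lambda|^{1/2}$ and $\nabla_\ve u=(\nabla u,\ve u)$. We often omit the subscript $\lambda$, and we decrease $\lambda_0$ when needed. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\|u\|_{2,p}^2=\sum_x\|u(x)\|_p^2$. A superscript $z$ means evaluation at $\omega^z$. The probability space is enlarged to carry the independent copies.

\begin{lemma}\label{lem:sector}
For $u\in\ell^2$ we have $\Re\big(e^{-i\arg\lambda/2}\la\bar u,L_\lambda u\ra\big)\ge c|\nabla_\ve u|_2^2$.
\end{lemma}
\proof
By (H1) and (H3) we can fix a small $\lambda_1>0$ such that $B=\lambda_1^{-1}L_0+m_0\ge c/2$. Then $L_\lambda=(1-\lambda/\lambda_1)L_0+\lambda B+O(\lambda^2)$ in operator norm. The operators $L_0$ and $B$ are real and symmetric, and $|\arg\lambda|/2\le3\pi/8$. The claim follows.
\qed

Therefore $L$ is invertible on $\ell^2$ and on stationary $L^2$ fields, with analytic inverse. In both settings $Lv=\nabla_\ve^*g$ implies that the norm of $\nabla_\ve v$ is at most $C$ times that of $g$. We call this the \emph{energy estimate}. Lemma \ref{lem:meyers} improves it to an exponent $q>2$, which we now fix. It also shows that the stationary field
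\[
\psi=L^{-1}f
\]
is bounded for each $\lambda$. We write $\tilde\psi=\psi-\E\psi$.

\begin{lemma}\label{lem:conv}
As $\lambda\to0$, $\nabla_\ve\psi\to(E_e-e,0)$ in $L^2(\Omega)$.
\end{lemma}
\proof
For a bounded stationary $\phi$ we have $L(\psi-\phi)=\nabla^*a(E_e-e-\nabla\phi)+\lambda(\rho-m\phi)$. By the energy estimate, $\limsup\|\nabla_\ve(\psi-\phi)\|_2\le C\|E_e-e-\nabla\phi\|_2$, which can be made arbitrarily small.
\qed

Since $H=-\E[ae\cdot\nabla\psi]+\lambda\E[\rho\psi]$, this proves part a) of the theorem. Independence was not used, so the periodic case is covered too.

We next study the dependence of $\psi$ on one label. We have $L(\psi-\psi^z)=\nabla_\ve^*g_z$, where
\begin{equation}\label{eq:gz}
g_z=\Big(-(a-a^z)(e+\nabla\psi^z),\ \ \lambda\ve^{-1}\big[\rho-\rho^z-(m-m^z)\psi^z\big]\Big).
\end{equation}
Put $K_p=1+\|\nabla_\ve\psi\|_p$. By quasi-locality, $|g_z(y)|\le e^{-c|y-z|}X_z$ for random variables with $\|X_z\|_p\le CK_p$. Hölder's inequality gives, for every random field $G$,
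\begin{equation}\label{eq:holder}
\sum_z\E|\la G,g_z\ra|^2\le CK_p^2\,\|G\|_{2,p^*}^2,\qquad\frac1p+\frac1{p^*}=\frac12 .
\end{equation}
We will use the $L^p$ Efron--Stein inequality \cite[Theorem 2]{BBLM}: for $p\ge2$ and every function $X\in L^p$ of the labels,
\begin{equation}\label{eq:ES}
\|X-\E X\|_p\le C_p\Big\|\Big(\sum_z|X-X^z|^2\Big)^{1/2}\Big\|_p .
\end{equation}

\begin{lemma}\label{lem:moments}
Let $p<\infty$. For small $|\lambda|$ we have $K_p\le C_p$ and $\|\psi\|_p^2\le C_p\log(1/\ve)$. Moreover, for deterministic $\eta\in\ell^1$,
\begin{equation}\label{eq:fluct}
\|\la\eta,\tilde\psi\ra\|_p^2\le C_pK_p^2\int_{[-\pi,\pi]^2}\frac{|\hat\eta(k)|^2}{\ve^2+|k|^2}\,dk .
\end{equation}
\end{lemma}
\proof
We may assume that $p$ is so large that $p^*\le q$, and that $p\ge q$. Write $\eta=\nabla_\ve^*g$ with $g=\nabla_\ve(\nabla_\ve^*\nabla_\ve)^{-1}\eta$. Then $|g|_2^2$ is comparable to the integral in \eqref{eq:fluct}. With $v=L^{-1}\eta$, symmetry gives $\la\eta,\psi-\psi^z\ra=\la\nabla_\ve v,g_z\ra$. By duality,
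\[
\Big\|\Big(\sum_z|\la\nabla_\ve v,g_z\ra|^2\Big)^{1/2}\Big\|_p^2=\sup_{\|Y\|_{p^*}=1}\sum_z\E|\la\nabla_\ve(Yv),g_z\ra|^2,
\]
where $Y$ ranges over random variables. Since $L(Yv)=\nabla_\ve^*(Yg)$, Lemma \ref{lem:meyers} gives $\|\nabla_\ve(Yv)\|_{2,p^*}\le C|g|_2$. Now \eqref{eq:holder} and \eqref{eq:ES} prove \eqref{eq:fluct}.

Taking $\eta=\delta_0$ and $\eta=\delta_x-\delta_0$, we get
\[
\|\tilde\psi\|_p^2\le CK_p^2\log(1/\ve),\qquad\|\psi(x)-\psi(0)\|_p^2\le CK_p^2\log(2+|x|).
\]
The expectation of the equation $L\psi=f$ reads
\begin{equation}\label{eq:mean}
\E[m\psi]=\E\rho .
\end{equation}
Thus $(\bar m+O(\lambda))\E\psi=O(1+\|\tilde\psi\|_2)$, and $\|\psi\|_p^2\le CK_p^2\log(1/\ve)$. In particular $\ve\|\psi\|_p=o(1)K_p$.

To bound $\nabla\psi$, let $\ve\le\kappa\le1/2$ and $u=\psi-\psi(0)$. Then
\[
(L+\kappa^2)u=f+\kappa^2u-\lambda\psi(0)\,m1=\nabla_\kappa^*g,\qquad|g|\le C\big(1+\kappa|u|+\ve^2\kappa^{-1}|\psi(0)|\big).
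\]
Apply \eqref{eq:pointwise} and take $L^p$ norms. Minkowski's inequality gives
\[
\|\nabla\psi\|_p\le C\kappa^{-2/q}\Big(1+\big(\kappa\sqrt{\log(1/\kappa)}+\ve/\kappa\big)K_p\Big).
\]
Since $q>2$, choosing first $\kappa$ and then $\ve$ small yields $K_p\le C+K_p/2$. As $K_p$ is finite, the proof is complete.
\qed

By interpolation, the convergence in Lemma \ref{lem:conv} holds in every $L^p$. So $E_e$ has all moments and $V$ is finite.

For a stationary field $u$ with spectral measure $S_u$ on $[-\pi,\pi]^2$, define
\[
\|u\|_-^2=\int\frac{\ve^2}{\ve^2+|k|^2}\,dS_u(k).
\]
If $u$ is fixed and centered, then $S_u(\{0\})=0$ by ergodicity, so $\|u\|_-\to0$ as $\ve\to0$. By Cauchy--Schwarz and Lemma \ref{lem:sector},
\begin{equation}\label{eq:dual}
|\E[u_1\,\lambda L^{-1}u_2]|\le C\|u_1\|_-\|u_2\|_- .
\end{equation}

Fix a real even $\Theta\in C_c^\infty(\R^2)$ and let $\eta_\ve$ have Fourier transform $\Theta(k/\ve)$. In the next two lemmata $\lambda=s\ve^2$, with $s\in[1/2,3/2]$ fixed. This changes the previous estimates only by constants.

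\begin{lemma}\label{lem:homog}
The matrices $\bar a$ and $\bar a_\varpi$ are positive definite. Moreover, with $v=L^{-1}\eta_\ve$ and $\bar v=(\nabla^*\bar a\nabla+\lambda\bar m)^{-1}\eta_\ve$,
\[
\|\nabla v-E_i\nabla_i\bar v\|_{2,2}\to0\qquad\text{as }\ve\to0 .
\]
\end{lemma}
\proof
For the moment let $\bar v$ be any real deterministic function with $|\nabla_\ve\bar v|_2\le C$ and Fourier support in $|k|\le C\ve$. Then $|\nabla^2\bar v|_2\le C\ve$. Given $\delta>0$, choose bounded stationary $\phi_i$ with $\|E_i-\mathbf e_i-\nabla\phi_i\|_2\le\delta$, and put $w=\bar v+\phi_i\nabla_i\bar v$. The product rule and the decay of the kernels give
\begin{equation}\label{eq:twoscale}
\nabla w\approx E_i\nabla_i\bar v,\qquad a\nabla w\approx(aE_i)\nabla_i\bar v,\qquad\ve\,mw\approx\ve\,(m_01)\bar v .
\end{equation}
Here $\approx$ means that the difference has $\|\cdot\|_{2,2}$ norm at most $C\delta+o(1)$. Applying (H3) to $w$, we obtain $\la\nabla\bar v,\bar a\nabla\bar v\ra\ge c|\nabla\bar v|_2^2-C\delta-o(1)$. Concentrating the frequencies of $\bar v$ near one direction shows that $\bar a\ge c$. The same proof applies to $\bar a_\varpi$.

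Now let $\bar v$ be as in the statement. It has the properties just used. By \eqref{eq:twoscale},
\[
L(w-v)=\nabla^*\big((aE_i-\bar a\mathbf e_i)\nabla_i\bar v\big)+\lambda(m_01-\bar m)\bar v+\nabla_\ve^*g,\qquad g\approx0 .
\]
Since $\nabla^*(aE_i-\bar a\mathbf e_i)=0$, the first two terms are finite sums of products $uh$. Here $u$ is a fixed centered stationary field, and $h$ is deterministic, with $|h|_2\le C\ve$ and Fourier support in $|k|\le C\ve$. For such a product, Plancherel's theorem gives
\[
\|\nabla_\ve(\nabla_\ve^*\nabla_\ve)^{-1}(uh)\|_{2,2}^2\le C|h|_2^2\int\frac{dS_u(k)}{\ve^2+|k|^2}\le C\|u\|_-^2\to0 .
\]
The energy estimate gives $\nabla v\approx\nabla w$, and $\delta$ is arbitrary.
\qed

Recall that every $X\in L^2(\Omega)$ has an orthogonal decomposition $X=\sum_SX_S$ over the finite sets $S\subset\Z^2$, where $X_S$ depends only on the labels in $S$ and has zero mean in each of them. We have $\E[X-X^z|\mathfrak F_z]=\sum_{\max S=z}X_S$. Therefore
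\begin{equation}\label{eq:var}
\Var X=\sum_z\big\|\E[X-X^z\,|\,\mathfrak F_z]\big\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:variance}
As $\ve\to0$,
\[
\Var\la\eta_\ve,\psi_{s\ve^2}\ra\to\Phi(s):=\int_{\R^2}\Theta(k)^2\frac{k\cdot Vk}{(\bar ms+k\cdot\bar ak)^2}\,\frac{dk}{4\pi^2}.
\]
\end{lemma}
\proof
Let $X=\la\eta_\ve,\psi\ra$, so that $X-X^z=\la\nabla_\ve v,g_z\ra$. By Lemma \ref{lem:meyers}, $\|\nabla_\ve v\|_{2,q}\le C$. Interpolating, we see that the convergence in Lemma \ref{lem:homog} holds in $\|\cdot\|_{2,q'}$ for $2<q'<q$. Also, $\nabla_\ve\psi^z\to(E_e^z-e,0)$ in every $L^p$. By Hölder's inequality, as in \eqref{eq:holder}, we may therefore replace $g_z$ by $(-(a-a^z)E_e^z,0)$ and $\nabla v$ by $E_i\nabla_i\bar v$. Since $|\nabla^2\bar v|_2\to0$, we may also freeze $\nabla_i\bar v$ at $z$. This proves
\[
\sum_z\big\|X-X^z+\nabla_i\bar v(z)\,P_i(\omega,\omega^z)\big\|_2^2\to0 .
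\]
By \eqref{eq:var} and stationarity, $\Var X=\la\nabla\bar v,V\nabla\bar v\ra+o(1)$. Plancherel's theorem concludes the proof.
\qed

In the next lemma and in the proof of b), primes denote derivatives in $\lambda$. We have $L\psi'=\mathsf r$, where $\mathsf r=f'-L'\psi$. The lemma says that the random mass can be replaced by its mean.

\begin{lemma}\label{lem:mass}
As $\lambda\to0$ in $\Sigma$, $\|\tilde\psi\|_-\le C$ and $\|\mathsf r+\bar m\tilde\psi\|_-\to0$.
\end{lemma}
\proof
By \eqref{eq:fluct}, the spectral measure of $\tilde\psi$ has density at most $C(\ve^2+|k|^2)^{-1}$. This proves the first claim. By \eqref{eq:mean}, $\E\mathsf r=\lambda\E[\rho'-m'\psi]\to0$. So it suffices to show that $\|Y-\E Y\|_-\to0$ for $Y=f'-(L'-\bar m)\psi$. For deterministic $\eta$,
\[
\la\eta,Y-Y^z\ra=\big\la\eta,\,f'-(f')^z-(L'-(L')^z)\psi^z\big\ra-\big\la(L'-\bar m)\eta,\,\psi-\psi^z\big\ra .
\]
By Lemma \ref{lem:moments}, the squared $L^2$ norms of the first term add up to at most $C\log(1/\ve)|\eta|_2^2$. By \eqref{eq:holder} and Lemma \ref{lem:meyers}, those of the second term add up to at most $C\|g\|_{2,q}^2$, where
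\[
g=\mathcal K(L'-\bar m)\eta,\qquad\mathcal K=\nabla_\ve(\nabla_\ve^*\nabla_\ve)^{-1}.
\]
The convolution operator $\E L'-\bar m$ has symbol $O(|k|+\ve^2)$, so $|\E g|_2\le C|\eta|_2$. The kernel of $\mathcal K$ has squared $\ell^2$ norm $O(\log(1/\ve))$, and $L'$ is quasi-local. Applying \eqref{eq:ES} to each $g(x)$ and summing over $x$, we get $\|g-\E g\|_{2,q}^2\le C\log(1/\ve)|\eta|_2^2$.

Hence $\Var\la\eta,Y\ra\le C\log(1/\ve)|\eta|_2^2$. This means that the spectral density of $Y-\E Y$ is at most $C\log(1/\ve)$, and so $\|Y-\E Y\|_-^2\le C\ve^2\log^2(1/\ve)$.
\qed

\proofof{Theorem \ref{thm:abstract} b)}
Differentiating twice and using the symmetry of $L$,
\[
H''=2\E[\mathsf r\,\psi']+2\E[f''\psi]-\E[\psi\,L''\psi].
\]
The last two terms are $O(\log(1/\ve))$. By \eqref{eq:dual} and Lemma \ref{lem:mass}, $\lambda H''$ is bounded in $\Sigma$ and
\[
\lambda H''=-2\bar m\,\E[\tilde\psi\,\lambda\psi']+o(1).
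\]
By Vitali's theorem it is enough to compute the limit for real $\lambda=\ve^2$.

Choose $0\le\Theta\le1$ with $\Theta=1$ on $|k|\le R$. The functions $\Phi_\ve(s)=\E[\la\eta_\ve,\tilde\psi_{s\ve^2}\ra^2]$ are analytic in $|s-1|<1/2$, and bounded uniformly in $\ve$ by \eqref{eq:fluct}. By Lemma \ref{lem:variance} and Vitali's theorem, $\Phi_\ve'(1)\to\Phi'(1)$. On the other hand,
\[
\Phi_\ve'(1)=2\E[(\eta_\ve*\eta_\ve*\tilde\psi)\,\lambda\psi'].
\]
The bound on the spectral density of $\tilde\psi$ gives $\|\tilde\psi-\eta_\ve*\eta_\ve*\tilde\psi\|_-\le C/R$. By \eqref{eq:dual}, $\lambda H''=-\bar m\Phi'(1)+O(1/R)+o(1)$. Letting $R\to\infty$,
\[
\lim\lambda H''=2\bar m^2\int_{\R^2}\frac{k\cdot Vk}{(\bar m+k\cdot\bar ak)^3}\,\frac{dk}{4\pi^2}=\bar mA .
\]
For the last equality, substitute $k=\bar m^{1/2}\bar a^{-1/2}y$ and use $\int|y|^2(1+|y|^2)^{-3}dy=\pi/2$.
\qed

It remains to understand when $A$ vanishes. Null sets are preserved by finite modifications of $\omega$. So for almost every $\omega$ the fields $E_e,E_i$ are defined, and grow at most polynomially, at all its finite modifications.

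\begin{lemma}\label{lem:invisible}
If $A=0$, then $P_i(\omega,\omega')=0$ for almost every $\omega$, all its finite modifications $\omega'$, and $i=1,2$.
\end{lemma}
\proof
By \eqref{eq:gz} and the energy estimate, $\|\nabla(\psi-\psi^z)\|_{2,2}\le C$. By Fatou's lemma, $E_e-E_e^z\in\ell^2$ almost surely, and the same holds for $E_i$. These differences are curl-free. Hence they lie in the $\ell^2$ closure of the gradients and are orthogonal to divergence-free $\ell^2$ fields.

Let $\omega',\omega''$ be finite modifications of $\omega$. From here to the end of the section, primes denote evaluation at these configurations. Put $\alpha=E_i-E_i'$ and $\beta=E_e''-E_e'$. Then
\[
P_i(\omega,\omega'')-P_i(\omega,\omega')-P_i(\omega',\omega'')=\la(a-a')E_i,\beta\ra+\la\alpha,(a'-a'')E_e''\ra .
\]
The fields $(a-a')E_i+a'\alpha$ and $(a'-a'')E_e''-a'\beta$ are divergence-free and in $\ell^2$. So the right side equals $-\la a'\alpha,\beta\ra+\la\alpha,a'\beta\ra=0$. Thus $P_i$ is an additive cocycle.

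Let $\E_z$ be the average over $\omega_z$, and let $W_z(\omega)$ be the average of $P_i(\omega,\omega^z)$ over the independent copy. The cocycle identity gives
\[
P_i(\omega,\omega^z)=W_z-W_z^z,\qquad\E_zW_z=0,\qquad(1-\E_y)W_z=(1-\E_z)W_y .
\]
So $(W_z)_S=0$ if $z\notin S$, and $(W_z)_S=(W_y)_S$ if $y,z\in S$. If $A=0$, then $\xi_i=0$. By stationarity, $(W_z)_S=0$ whenever $z=\max S$. Hence all the $W_z$ vanish, and so does $P_i$.
\qed

\proofof{Theorem \ref{thm:abstract} c)}
Fix a typical $\omega$ and let $B=\{x\cdot\bar a^{-1}x<1\}$. Let $\omega'$ agree with $\varpi$ on $NB$ and with $\omega$ elsewhere. We identify a lattice field $X$ with the function $X(\lfloor Nx\rfloor)$ on $\R^2$, and let $N\to\infty$. By the ergodic theorem, $E_i\rightharpoonup\mathbf e_i$ and $aE_i\rightharpoonup\bar a\mathbf e_i$ weakly in $L^2_{\rm loc}$. The same holds for the periodic configuration, with $\bar a_\varpi$.

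The field $\beta=E_e'-E_e$ satisfies $\la\beta,a'\beta\ra=\la\beta,(a-a')E_e\ra$. Hence $|\beta|_2\le C|(a-a')E_e|_2\le CN$. Along a subsequence, $E_e'\rightharpoonup\bar E$ and $a'E_e'\rightharpoonup\bar J$, where $\bar E-e$ is a square-integrable gradient and $\operatorname{div}\bar J=0$.

We use two facts about these sequences. First, the product of a curl-free and a divergence-free sequence converges, in distributions, to the product of the limits. This is the div--curl lemma \cite[Chapter 1]{JKO}, whose proof on the lattice is the same summation by parts. Second, $X\cdot aY-aX\cdot Y\to0$ in distributions, because $a$ is symmetric and decays exponentially. The same is true for $a'$.

On compact subsets of $B$, the kernel $a'$ is exponentially close to $a^\varpi$. Passing to the limit in $E_i^\varpi\cdot a'E_e'$ and in $a^\varpi E_i^\varpi\cdot E_e'$, we find $\bar J=\bar a_\varpi\bar E$ on $B$. Likewise $\bar J=\bar a\bar E$ outside $B$. This is the classical problem of an elliptic inclusion. Its unique solution is constant on $B$, with value $E_*$ given by
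\[
(\bar a+\bar a_\varpi)E_*=2\bar ae .
\]
Indeed, in coordinates where $\bar a$ is the identity, the potential is $E_*\cdot x$ in $B$ and $e\cdot x+(E_*-e)\cdot x/|x|^2$ outside.

Take $\phi\in C_c^\infty$ equal to $1$ near $\overline B$. The same two facts give
\[
\frac{P_i(\omega,\omega')}{N^2}=\int\phi\,\big(aE_i\cdot E_e'-E_i\cdot a'E_e'\big)+o(1)\to|B|\,\mathbf e_i\cdot(\bar a-\bar a_\varpi)E_* .
\]
If $A=0$, Lemma \ref{lem:invisible} forces $\bar aE_*=\bar a_\varpi E_*$. Then $E_*=e$, and $\bar a_\varpi e=\bar ae$.
\qed

\section{Random Lorentz gases}\label{sec:billiards}

In this section we construct $L_\lambda$ and $f_\lambda$ for a random Lorentz gas and verify (H1)--(H3). Let $Ug=g\circ\cF$, and let $\cI(r,\varphi)=(r,-\varphi)$ be the time reversal, so that $\cI\cF\cI=\cF^{-1}$. Let $\Pi$ be the conditional expectation on the partition $\{\cN_x\}$, and put
\[
Q=1-\Pi,\qquad T=QU .
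\]
We identify the range of $\Pi$ with the functions on $\Z^2$. Unmarked norms are those of $L^2(\mu)$. Up to translation, the first $n$ iterates of $\cF^{\pm1}$ on $\cN_x$ take only finitely many forms as $x$ and $\omega$ vary. We refer to this as \emph{finiteness of types}.

We rely on two results from the theory of dispersing billiards. The first is the local ergodic theorem, which does not require recurrence \cite[Section 4]{L1}, \cite[Theorems 2.3 and 2.4]{L2}.

\begin{itemize}
\item[(B0)] For every $\omega$, local stable and unstable manifolds exist almost everywhere. Their lengths contract at a uniform exponential rate under $\cF$ and $\cF^{-1}$, respectively. A measurable function on $\cM_i$ which, outside a null set, is constant on the manifolds of both families is constant almost everywhere.
\end{itemize}

The second is the functional framework of \cite{DZ1,DZ2}, in the version of \cite[Section 3]{DPZ}, where functions are densities with respect to $\mu$. We conjugate it by $\cI$, so that the transfer operator becomes $U$.

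The weak norm $|h|_w$ is the supremum of $|\int_Wh\phi|$ over homogeneous unstable curves $W$ and test functions with $|\phi|_{C^\alpha(W)}\le1$. The strong norm $\|h\|_\cB$ controls two quantities, for suitable $\alpha'<\alpha$ and $\beta,\beta'>0$. One is $|W|^{-\beta}|\int_Wh\phi|$ for $|\phi|_{C^{\alpha'}}\le1$. The other is $t^{-\beta'}$ times the change of $\int_Wh\phi$, for $|\phi|_{C^\alpha}\le1$, when $W$ and $\phi$ are moved by $t$ within their homogeneity strip. Let $\cB_x\subset\cB^w_x$ be the corresponding completions of $C^1(\cN_x)$. We use the following properties \cite[Lemmas 3.2, 3.3 and 3.14]{DPZ}.

\begin{itemize}
\item[(B1)] The unit ball of $\cB_x$ is relatively compact in $\cB_x^w$. Integration against a $C^1$ function is continuous on $\cB_x^w$.
\item[(B2)] A function that is $1/2$-Hölder on each component of the domain of smoothness of $\cF$, such as $\tau$ or $\Delta$, is a bounded multiplier of $\cB_x$.
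\item[(B3)] For $h\in\cB_y$, all $x$ and all $n\ge0$,
\[
|1_{\cN_x}U^nh|_w\le C|h|_w,\qquad\|1_{\cN_x}U^nh\|_\cB\le Ce^{-cn}\|h\|_\cB+C|h|_w .
\]
\end{itemize}

These are stated for tables on a torus. The constants in (B3) depend only on the bounds for the curvature, the $C^3$ norm of the boundary and the free path \cite[Theorems 2.2 and 2.5]{DZ2}. The number of scatterers does not enter: the proof follows the iterates of one curve, or of a pair of curves, and uses only the cones, the distortion bounds and the one-step expansion (cf.\ \cite[Section 4]{CL}). For given $n$ and $y$, the orbits involved in (B3) are those of a periodic configuration with a large period. So (B3) holds for all $\omega$, with the same constants.

We also need that, for each $\delta>0$,
\begin{equation}\label{eq:interp}
|h|_w\le\delta\|h\|_\cB+C_\delta\sup_{|\phi|_{C^1(\cN_x)}\le1}\Big|\int h\phi\,d\mu\Big|,\qquad h\in\cB_x .
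\end{equation}
Indeed, short curves contribute at most $\delta\|h\|_\cB$. On a curve of length bounded below, at a similar cost, we may smooth the test function, cut it off near the endpoints (a smooth cutoff is an average of sharp ones), and average over small vertical translations against a smooth kernel. The result is the integral of $h$ against a function of bounded $C^1$ norm. In particular, elements of $\cB_x$ are determined by the distributions they define.

From now on $\cB$ is the $\ell^2$ sum of the spaces $\cB_x$, and $|\cdot|_w$ is the $\ell^2$ sum of the weak norms.

Our first lemma is a uniform Hopf argument. Cut each $\cM_i$ into $4^k$ equal coordinate rectangles, and let $J_k$ be the corresponding conditional expectation. For $|\zeta|=1$ define the seminorm
\[
\mathsf n_\zeta(g)=\|Qg\|+|\nabla\Pi g|_2+|\zeta-1|\,|\Pi g|_2 .
\]

\begin{lemma}\label{lem:hopf}
Fix $\omega$. Let $g_j\in L^2(\mu)$ and $|\zeta_j|=1$ satisfy $\mathsf n_{\zeta_j}(g_j)\le C$ and $\|Ug_j-\zeta_jg_j\|\to0$. Then $\mathsf n_{\zeta_j}(J_kg_j)\to0$ for every $k$.
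\end{lemma}
\proof
We omit the index $j$, and we may pass to subsequences. So assume that $\|J_kg-J_0g\|$ has a limit $\alpha_k$ for each $k$. The $\alpha_k$ increase to a finite limit $\alpha$. Put $\delta_k=(\alpha^2-\alpha_k^2)^{1/2}$, so that $\delta_k\to0$ and $\lim_j\|J_lg-J_kg\|\le\delta_k$ for $l\ge k$.

\emph{Step 1.} We claim that, for all $k$ and $n\in\Z$,
\begin{equation}\label{eq:almost}
\limsup_j\|(U^n-\zeta^n)J_kg\|\le2\delta_k .
\end{equation}
On each $\cN_x$, the range of $U^nJ_k$ is one of finitely many finite-dimensional spaces. Hence, as $l\to\infty$,
\[
\|(1-J_l)U^nJ_k\|\to0,\qquad\|(1-J_l)U^nJ_kg\|\le o(1)\,\|U^nJ_kg-\Pi g\|\le o(1)\,\mathsf n_\zeta(g),
\]
uniformly in $j$. By the second estimate it suffices to bound $J_l(U^n-\zeta^n)J_kg$ for fixed $l$. Up to a term vanishing as $j\to\infty$, this equals
\[
-J_l(U^n-\zeta^n)(J_{l'}g-J_kg)-J_lU^n(1-J_{l'})g
\]
for any $l'\ge\max(k,l)$. The first term has limiting norm at most $2\delta_k$. The second is small for large $l'$, by the adjoint of the first estimate and because $\|(1-J_{l'})g\|\le\|Qg\|$. This proves \eqref{eq:almost}.

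\emph{Step 2.} We show that $\alpha=0$. Otherwise, choose $k_1<k_2<\cdots$ with $\alpha_{k_1}>0$ and $\delta_{k_l}\le4^{-l}$. Choose $n_l$ with $n_l^2\,2^{k_l}e^{-cn_l}\le2^{-l}$, where $c$ is the rate in (B0). Set
\[
u_l=J_{k_l}g-J_0g,\qquad u_l^\pm=\zeta^{\mp n_l}U^{\pm n_l}J_{k_l}g-J_0g .
\]
For each $N$ and all large $j$, Step 1 gives
\[
\sum_{l\le N}4^l\big(\|u_{l+1}-u_l\|^2+\|u_l^+-u_l\|^2+\|u_l^--u_l\|^2\big)\le C\|u_1\|^2,
\]
with $C$ independent of $N$. So there is a scatterer on which $u_1\neq0$ and the same inequality holds, with all norms restricted to its cylinder $\cM_i$. Normalize $u_1$ to have norm one there, and translate the site of this scatterer to the origin.

Let $N\to\infty$. By compactness of $\Omega$ and finiteness of types, along a subsequence we obtain a limit configuration and limit functions $u_l,u_l^\pm$ on one of its cylinders $\cM_i$. These converge to a common limit $u$ as $l\to\infty$, in $L^2$ and almost everywhere. The function $u$ is not constant, since $J_{k_1}u=u_1$ has mean zero and norm one.

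The value of $u_l^+$ at a point depends only on the rectangle of level $k_l$ containing its $n_l$-th iterate. Now $\cF^{n_l}\cM_i$ meets $O(n_l^2)$ cylinders and $\mu$ is invariant. So the points of $\cM_i$ whose $n_l$-th iterate is within $Ce^{-cn_l}$ of the boundary of a rectangle have measure $O(2^{-l})$. By Borel--Cantelli, for almost every point and all large $l$, $u_l^+$ is constant on the stable manifold of that point. Thus $u$ is constant on stable manifolds outside a null set. Using $u_l^-$, the same is true for unstable manifolds. This contradicts (B0).

\emph{Step 3.} Let $c(i)$ be the value of $J_0g$ on $\cM_i$. Write $i\to i'$ if $Y=\cM_i\cap\cF^{-1}\cM_{i'}$ has positive measure. Then
\[
\int_Y(Ug-\zeta g)=\mu(Y)\big(c(i')-\zeta c(i)\big)+\int_{\cF Y}(g-J_0g)-\zeta\int_Y(g-J_0g).
\]
By finiteness of types, $\mu(Y)$ is bounded below, and the indicators of $Y$ and $\cF Y$ are uniformly approximated in $L^2$ by their images under $J_k$. Step 2 therefore gives $\sum_{i\to i'}|c(i')-\zeta c(i)|^2\to0$.

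For each $i$ there are $i',i''$ with $i\to i'\to i''$ and $i\to i''$. They are obtained by perturbing a trajectory that leaves the $i$-th scatterer and grazes another one \cite[proof of Lemma 4.3]{CL}. Hence $|\zeta-1|^2\sum_i|c(i)|^2\to0$, and then $\sum_{i\to i'}|c(i')-c(i)|^2\to0$. Finally, two scatterers attached to equal or adjacent sites are joined by a chain of arrows of bounded length: list the scatterers met by a generic segment between them. Thus $\mathsf n_\zeta(J_0g)\to0$. Together with Step 2, this proves the lemma.
\qed

The next lemma is the exponential decay of the memory kernel. Fix a configuration $\omega^*$ that contains every finite pattern of labels. Estimates involving finitely many sites and iterates hold for all $\omega$ as soon as they hold for $\omega^*$.

\begin{lemma}\label{lem:memory}
For all $\omega$ and $n$, the norm of $T^n$ on $\cB$ is at most $Ce^{-cn}$.
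\end{lemma}
\proof
It suffices to show that $T$ has spectral radius less than $1$ for $\omega=\omega^*$. The operator $U^n$ connects each site to $O(n^2)$ sites. So (B3) and Schur's test give $\|U^nh\|_\cB\le Cn^2(e^{-cn}\|h\|_\cB+|h|_w)$. Moreover, $T^n-U^n=-\sum_{l<n}T^{n-1-l}\Pi U^{l+1}$ is bounded from the weak norm to the strong one. Hence there is $N$ with
\begin{equation}\label{eq:LY}
\|T^Nh\|_\cB\le\tfrac14\|h\|_\cB+C|h|_w .
\end{equation}
By (B1), the unit ball of each $\cB_x$ has a finite $\delta$-net for the weak norm, made of $C^1$ functions in that ball. Apply this site by site, with $\delta$ small, and use \eqref{eq:LY}. We find that every $h$ with $\|h\|_\cB=1$ splits as $h=h_1+h_2$, with
\[
\|h_1\|_\cB\le1,\qquad\|h_1\|\le C,\qquad\|h_2\|_\cB\le2,\qquad\|T^Nh_2\|_\cB\le\tfrac34 .
\]

Suppose that $\zeta$ is a spectral value of maximal modulus and that $|\zeta|\ge1$. For $r\downarrow1$, let $R=(r\zeta-T)^{-1}$ and let $\Lambda$ be its norm on $\cB$. Then $\Lambda\ge((r-1)|\zeta|)^{-1}$. Choose $h$ with $\|h\|_\cB=1$ and $\|Rh\|_\cB\ge\frac9{10}\Lambda$. Since $Rh_2=(r\zeta)^{-N}RT^Nh_2+O(1)$, the element $g=Rh_1/\Lambda$ satisfies
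\[
\tfrac18\le\|g\|_\cB\le1,\qquad\|Tg-\zeta g\|_\cB\to0 .
\]
Since $T$ is a contraction of $L^2(\mu)$, the Neumann series for $Rh_1$ also converges there. Therefore
\[
\|g\|\le C\frac{(r-1)|\zeta|}{r|\zeta|-1}\le C,\qquad\|Tg-\zeta g\|\to0 .
\]

We claim that $\|J_kg\|\to0$ for each $k$. If $|\zeta|>1$, then $\|g\|\to0$. If $|\zeta|=1$, then $\|\Pi Ug\|^2=\|g\|^2-\|Tg\|^2\to0$, so $\|Ug-\zeta g\|\to0$. Also $\Pi g\to0$, because $\Pi T=0$. The claim then follows from Lemma \ref{lem:hopf}.

By \eqref{eq:interp}, $|g|_w\le\delta+C_\delta(\|J_kg\|+2^{-k}\|g\|)$ for all $\delta$ and $k$. Hence $|g|_w\to0$. Now \eqref{eq:LY} gives $\|g\|_\cB\le\|T^Ng\|_\cB+o(1)\le\frac14\|g\|_\cB+o(1)$, a contradiction.
\qed

We treat two clocks at once. In \emph{real time}, $\tau$ is the free path. In \emph{collision time}, we set $\tau\equiv1$. Define
\[
U_\lambda=e^{-\lambda\tau}U,\qquad S_\lambda=\sum_{n\ge0}(QU_\lambda)^nQ,\qquad
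L_\lambda u(x)=\int_{\cN_x}(1-U_\lambda-U_\lambda S_\lambda U_\lambda)u\,d\mu .
\]
By (B2), $U_\lambda$ is an entire family of operators on $\cB$. By Lemma \ref{lem:memory}, the series converges exponentially in $\cB$ for $|\lambda|<\lambda_0$, uniformly in $\omega$. In collision time it does so for $\Re\lambda>-\lambda_0$. For $\Re\lambda>0$ it also converges in $L^2$. The operator $L_0$ is the same for both clocks.

Since $\tau\circ\cI\cF=\tau$, the operators $U_\lambda$, $Q$ and $S_\lambda$ are symmetric for the bilinear form $\int(g\circ\cI)\,h\,d\mu$. Hence $L_\lambda$ is symmetric.

To write $L_0$ in divergence form, join each pair of sites by a shortest lattice path, chosen in a translation-invariant way. For a bond $\mathsf b$, let $\nu_{\mathsf b}(w)$ be the signed number of times that the path from the site of $w$ to the site of $\cF w$ crosses $\mathsf b$. Then $(U-1)u=\sum_{\mathsf b}\nabla u(\mathsf b)\,\nu_{\mathsf b}$ for functions $u$ on $\Z^2$. Since $S_0u=0$, we obtain $L_0=\nabla^*a\nabla$, with
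\begin{equation}\label{eq:a}
a(\mathsf b,\mathsf b')=\frac12\int\nu_{\mathsf b}\nu_{\mathsf b'}\,d\mu-\int(\nu_{\mathsf b}\circ\cI)\,S_0\nu_{\mathsf b'}\,d\mu .
\end{equation}
Here and below, pairings with $g\circ\cI$ are controlled by (B2), through the identity $\int(g\circ\cI)h=\int(g\circ\cI\cF)\,Uh$. In the same way, Lemma \ref{lem:memory} gives
\begin{equation}\label{eq:terms}
\Big|\int\bar u\,UT^nu\,d\mu\Big|\le Ce^{-cn}|\nabla u|_2^2,\qquad n\ge1 .
\end{equation}

\begin{lemma}\label{lem:elliptic}
In collision time, for all $\omega$, $\xi\in\R$ and $u\in\ell^2$,
\[
\Re\la\bar u,L_{i\xi}u\ra\ge c\big(|\nabla u|_2^2+|e^{i\xi}-1|^2|u|_2^2\big).
\]
\end{lemma}
\proof
Again we may take $\omega=\omega^*$. Let $\zeta=e^{i\xi}$ and $W=\bar\zeta U$. For $r<1$ put $g=\sum_{n\ge0}(rQW)^nu\in L^2(\mu)$. Then $\Pi g=u$ and $Qg=rQWg$. Since $W$ is unitary,
\[
\Re\int\bar u\,(1-W)g\,d\mu=\tfrac12\|g-Wg\|^2+(r^{-1}-1)\|Qg\|^2 .
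\]
By \eqref{eq:terms}, the left side differs from $\Re\la\bar u,L_{i\xi}u\ra$ by at most $C(1-r)|\nabla u|_2^2$.

If the lemma fails, there are $u_j,\xi_j$ with $\mathsf n_{\zeta_j}(u_j)=1$ and $\Re\la\bar u_j,L_{i\xi_j}u_j\ra\le1/j$. Take $r=1-1/j$. The identity above gives $\|Qg_j\|\le C$ and $\|Ug_j-\zeta_jg_j\|\to0$. By Lemma \ref{lem:hopf}, $\mathsf n_{\zeta_j}(u_j)\le\mathsf n_{\zeta_j}(J_0g_j)\to0$, which is absurd.
\qed

We can now express the correlations through $L_\lambda$. For $\Re\lambda>0$ let
\[
\hat C(\lambda)=\int_0^\infty e^{-\lambda t}C(t)\,dt\qquad\text{or}\qquad\hat C(\lambda)=\tfrac12C_0+\sum_{n\ge0}e^{-\lambda n}C_{n+1},
\]
according to the clock.

\begin{lemma}\label{lem:reduction}
For each clock there is $f_\lambda$ such that $L_\lambda,f_\lambda$ satisfy (H1)--(H3), with $a$ given by \eqref{eq:a} and $\bar m=\M(\tau)$. Moreover, for small $\lambda$ with $\Re\lambda>0$,
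\begin{equation}\label{eq:reduction}
\bar m\,\hat C(\lambda)=H_0(\lambda)-\E[f_\lambda\,L_\lambda^{-1}f_\lambda],
\end{equation}
where $H_0$ is analytic near $0$ and $H_0(0)=e\cdot\E[ae]$. In collision time, $L_\lambda$, $f_\lambda$ and $H_0$ are analytic for $\Re\lambda>-\lambda_0$, and \eqref{eq:reduction} holds whenever $\Re\lambda>0$. The same formula holds for periodic configurations.
\end{lemma}
\proof
We work in the Hilbert space of stationary functions on $\cM$, with squared norm $\M(|g|^2)$. There $U$ is unitary and $\Pi$ is an orthogonal projection. The operators $U_\lambda$ and $Q$ are symmetric for $[g,h]=\M((g\circ\cI)h)$. Let $G=(1-U_\lambda)^{-1}$.

In collision time put $b=\Delta$. In real time put $b=\Delta(1-e^{-\lambda\tau})/(\lambda\tau)$. In both cases $b\circ\cF^{-1}=-b\circ\cI$. Splitting the trajectory into free flights, we obtain
\[
\M(\tau)\,\hat C=H_1+\M(b\,UGb)=H_1-[b,Gb].
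\]
Here $H_1$ is the contribution of the initial flight. It equals $\frac12\M(\Delta^2)$ in collision time, and $\M\big(\Delta^2(\lambda\tau-1+e^{-\lambda\tau})/(\lambda\tau)^2\big)$ in real time. So $H_1$ is entire and $H_1(0)=\frac12\M(\Delta^2)$.

Write $e\cdot\mathbf q=\ell+\chi$, where $\ell=e\cdot x$ on $\cN_x$. The function $\chi$ is stationary, bounded, $C^1$ and $\cI$-invariant. Set $\tilde b=b+(1-U_\lambda)\chi$. At $\lambda=0$ this equals the lattice displacement $\Delta^\circ=(U-1)\ell$. Define
\[
f_\lambda(x)=\int_{\cN_x}(1+U_\lambda S_\lambda)\tilde b\,d\mu .
\]
Then $f_0=-L_0\ell=-\nabla^*ae$.

For $u\in\ell^2$ and $\Re\lambda>0$, the function $g=(1+S_\lambda U_\lambda)u$ satisfies $\Pi g=u$ and $Q(1-U_\lambda)g=0$. Consequently
\begin{equation}\label{eq:accretive}
\Re\la\bar u,L_\lambda u\ra=\Re\int\bar g\,(1-U_\lambda)g\,d\mu\ge c\min(\Re\lambda,1)\,|u|_2^2 .
\end{equation}
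So $\psi=L_\lambda^{-1}f_\lambda$ exists as a stationary field. Applying $Q(1-U_\lambda)$ and $\Pi(1-U_\lambda)$ to both sides, one checks that $G\tilde b=S_\lambda\tilde b+(1+S_\lambda U_\lambda)\psi$. By symmetry, $[\tilde b,G\tilde b]=[\tilde b,S_\lambda\tilde b]+\E[f_\lambda\psi]$. This proves \eqref{eq:reduction} with $\M(\tau)$ in place of $\bar m$, where
\[
H_0=H_1+2[\chi,\tilde b]-[\chi,(1-U_\lambda)\chi]-[\tilde b,S_\lambda\tilde b].
\]
Expanding $\Delta=\Delta^\circ+(U-1)\chi$ in $H_1(0)$, the terms containing $\chi$ cancel. By \eqref{eq:a},
\[
H_0(0)=\tfrac12\M\big((\Delta^\circ)^2\big)-[\Delta^\circ,S_0\Delta^\circ]=e\cdot\E[ae].
\]

It remains to check the hypotheses, with $m_\lambda=(L_\lambda-L_0)/\lambda$ and $\rho_\lambda=(f_\lambda-f_0)/\lambda$.

\smallskip\noindent
\textbf{(H1)}: Expand $S_\lambda$ in the formulas for $L_\lambda(x,y)$, $a$, $f_\lambda(x)$ and $H_0$. The $n$-th term is analytic in $\lambda$ and is $O(e^{-cn})$. By (RLG2), it only involves sites and labels within distance $C(n+1)$ of $x$. This gives analyticity and quasi-locality, which pass to $m_\lambda$ and $\rho_\lambda$ by Cauchy's estimates.

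\smallskip\noindent
\textbf{(H2)}: This follows from time reversal, as noted above.

\smallskip\noindent
\textbf{(H3)}: This is Lemma \ref{lem:elliptic} with $\xi=0$, together with \eqref{eq:accretive}.

\smallskip
Finally, $\E[L_\lambda1]=\M(1-e^{-\lambda\tau})-[U_\lambda1,S_\lambda U_\lambda1]$. The last term is $O(\lambda^2)$, because $QU_\lambda1=O(\lambda)$. Hence $\bar m=\M(\tau)$.
\qed

\proofof{Theorems \ref{thm:tail} and \ref{thm:pos}}
By Lemma \ref{lem:reduction} and Theorem \ref{thm:abstract}, for either clock $\hat C$ extends analytically to $\Sigma$, and
\begin{equation}\label{eq:singularity}
\hat C(\lambda)\to\frac{e\cdot\bar ae}{\M(\tau)}>0,\qquad\lambda\hat C''(\lambda)\to-A
\end{equation}
as $\lambda\to0$ with $|\arg\lambda|\le2\pi/3$. The constant $A$ depends only on the kernel $a$, so it is the same for both clocks. In real time, Lemma \ref{lem:tauber} gives parts b) and c) of Theorem \ref{thm:tail}, with $D=e\cdot\bar ae/\M(\tau)$.

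In collision time, Lemma \ref{lem:elliptic} shows that $L_{i\xi}$ is invertible on stationary $L^2$ fields for $\xi\notin2\pi\Z$. By \eqref{eq:reduction}, $\hat C$ extends analytically across these points. Therefore $\mathcal G(z)=\sum_{n\ge0}C_{n+1}z^n$ is analytic in a domain
\[
\{|z|<1+\delta,\ z\ne1,\ |\arg(1-z)|<\pi/2+\delta\},\qquad\delta>0 .
\]
Integrating \eqref{eq:singularity} gives $\hat C'=O(\log(1/|\lambda|))$. So $(1-z)\mathcal G''(z)\to-A$ as $z\to1$ in this domain. The transfer theorem of Flajolet and Odlyzko \cite{FO} states that a function which is analytic in such a domain, and is $o(|1-z|^{-1})$ as $z\to1$, has Taylor coefficients tending to $0$. Applied to $\mathcal G''+A/(1-z)$, it gives $(n+2)(n+1)C_{n+3}\to-A$. This proves part a).

For a periodic configuration, let $\lambda\downarrow0$ in \eqref{eq:reduction}. Theorem \ref{thm:abstract} a) gives $\sigma_\varpi=\bar a_\varpi$. Theorem \ref{thm:pos} now follows from Theorem \ref{thm:abstract} c).
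\qed

\proofof{Corollary \ref{cor:example}}
Attach to each site its own disc and the discs on three of its edges. Consider first $\gamma=1$. A disc added on an edge subtends a half-angle of at most $\pi/6$ from both endpoints. So it lies in the rhombus spanned by the edge and the centers of the two adjacent triangles, and these rhombi tile the plane. Its center is at distance at least $\sqrt3>3/2$ from all the other sites. Hence all the discs have disjoint interiors, and they are disjoint for $\gamma<1$.

For $\gamma=1$, each edge is covered by a chain of tangent discs centered on it. A line that avoids the interiors of the discs can cross an edge only at a point of tangency, and perpendicularly. It cannot do so for two sides of a triangle. Thus every segment of length $10$ meets the interior of a disc. By compactness and finiteness of types, this persists for $\gamma$ close to $1$.

The constant configuration $\mathbf 0$ consists of discs of radius $\gamma/2$ on the triangular lattice of spacing $1$. The constant configuration $\mathbf 1$ is its dilation by $2$. This dilation multiplies $C_n$ by $4$ and divides $\M(1)$ by $2$. Hence $\sigma_{\mathbf 1}=2\sigma_{\mathbf 0}$. Since $\sigma_{\mathbf 0}$ is positive definite, Theorem \ref{thm:pos} applies to every $e\ne0$.
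\qed

We end with a comment on the scope of the results.

\begin{remark}\rm
The smoothing in Theorem \ref{thm:tail} c) is needed because we control the flow only at low frequencies. Removing it would require estimates like those of \cite{BDL} for aperiodic tables, which we have not proved. We do not claim that $A>0$ for every non-trivial ensemble, but only under the condition of Theorem \ref{thm:pos}. The Poisson gas of \cite{EW} has overlapping scatterers and unbounded free flights, and is not covered by (RLG1)--(RLG2).
\end{remark}

\appendix
\section{Appendix: Two lemmata from analysis}

The first lemma uses the notation of Section \ref{sec:abstract}. Its proof uses Lemma \ref{lem:sector} and the decay of the kernels, but not independence.

\begin{lemma}\label{lem:meyers}
There are $q>2$ and $\delta>0$ with the following properties. Let $\lambda\in\Sigma$. Let either $L=L_\lambda$ and $\kappa=\ve$, or $L=L_\lambda+\kappa^2$ and $\ve\le\kappa\le1$. If $v$ is the $\ell^2$ solution of $Lv=\nabla_\kappa^*g$, with $g$ random, then
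\[
\|\nabla_\kappa v\|_{2,p}\le C\|g\|_{2,p}\qquad\text{for }2\le p\le q .
\]
Moreover, for each $\omega$ and all bounded $v,g$ solving this equation,
\begin{equation}\label{eq:pointwise}
|\nabla_\kappa v(y)|\le C\Big(\sum_x\big|e^{-\delta\kappa|x-y|}g(x)\big|^q\Big)^{1/q}.
\end{equation}
In particular, the kernel of $L^{-1}$ decays exponentially and bounded solutions are unique.
\end{lemma}
\proof
Write $L=\nabla_\kappa^*\mathbf a\nabla_\kappa$, where the kernel $\mathbf a$ is bounded by $Ce^{-c|x-y|}$. Let $\mathsf P=\nabla_\kappa(\nabla_\kappa^*\nabla_\kappa)^{-1}\nabla_\kappa^*$ be the orthogonal projection onto the range of $\nabla_\kappa$. Its symbol satisfies the Mikhlin estimates uniformly in $\kappa$. By Fubini's theorem and the vector-valued Calderón--Zygmund theorem \cite{BCP}, $\mathsf P$ is bounded on $\ell^{p_1}(\Z^2;L^{p_2})$ for $1<p_1,p_2<\infty$. So is $\mathbf a$.

Let $\zeta=e^{-i\arg\lambda/2}$. By Lemma \ref{lem:sector}, for a small fixed $t>0$ the operator $\mathsf R=\mathsf P(1-t\zeta\mathbf a)\mathsf P$ has norm at most $1-c$ on $\ell^2(L^2)$. By interpolation, its norm is at most $1-c/2$ for $(p_1,p_2)$ close to $(2,2)$. Since $\nabla_\kappa v=t\zeta\sum_{n\ge0}\mathsf R^n\mathsf Pg$, we get the first estimate, and also its deterministic version in $\ell^q$.

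For \eqref{eq:pointwise}, let $w(x)=e^{-\delta\kappa|x-y|}$. By the product rule, $\nabla_\kappa w^{\pm1}=w^{\pm1}(1+O(\delta))\nabla_\kappa$, where $O(\delta)$ stands for a small operator of finite range. Hence $wLw^{-1}=\nabla_\kappa^*(\mathbf a+O(\delta))\nabla_\kappa$, with an error that is small on $\ell^2$ and $\ell^q$. For small $\delta$ the previous argument applies to this operator. Applying the $\ell^q$ estimate to $wv$ gives \eqref{eq:pointwise}.
\qed

\begin{lemma}\label{lem:tauber}
Let $C(t)$ be the covariance of a real stationary process $X_t$ that is continuous in $L^2$. Assume that its Laplace transform extends analytically to $\Sigma$, and that $\hat C(\lambda)\to D$ and $\lambda\hat C''(\lambda)\to-A$ as $\lambda\to0$ with $|\arg\lambda|\le2\pi/3$. Then, as $t\to\infty$,
\[
\mathbf E\Big(\int_0^tX_s\,ds\Big)^2=2Dt+2A\log t+o(\log t),\qquad t^2(\vartheta*C)(t)\to-A,
\]
for every even Schwartz function $\vartheta$ with $\hat\vartheta(0)=1$ and $\hat\vartheta$ supported in $(-\lambda_0,\lambda_0)$.
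\end{lemma}
\proof
Write $C(t)=\int e^{i\xi t}d\nu(\xi)$, with $\nu$ finite and even. Then $\pi^{-1}\Re\hat C$ is the Poisson integral of $\nu$. So on $(-\lambda_0,\lambda_0)$ the measure $\nu$ has the continuous density $s(\xi)=\pi^{-1}\Re\hat C(i\xi)$, with $s(0)=D/\pi$. For $\xi>0$, integrate $\hat C''$ along the arc from $\xi$ to $i\xi$. Since $\hat C'(\xi)$ is real, we find $\operatorname{Im}\hat C'(i\xi)\to-\pi A/2$. Together with Cauchy's estimates, this gives
\[
s'(\xi)\to A/2,\qquad s''(\xi)=o(\xi^{-1}),\qquad s'''(\xi)=o(\xi^{-2})\qquad\text{as }\xi\downarrow0 .
\]
In particular $s(\xi)=D/\pi+A|\xi|/2+o(|\xi|)$. The first claim follows by inserting this into $\int2(1-\cos\xi t)\,\xi^{-2}\,d\nu(\xi)$, since the frequencies away from $0$ contribute $O(1)$.

The derivatives of $w=\hat\vartheta s$ satisfy the same three estimates, and
\[
(\vartheta*C)(t)=-\frac2t\int_0^\infty w'(\xi)\sin\xi t\,d\xi .
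\]
The integral over $(0,1/t)$ is $t^{-1}\big(\frac A2(1-\cos1)+o(1)\big)$. After two integrations by parts, the integral over $(1/t,\infty)$ is $t^{-1}\big(\frac A2\cos1+o(1)\big)$. This proves the second claim.
\qed

\end{document}
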